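\documentclass[a4paper]{article}

\usepackage[utf8]{inputenc}
\usepackage[textwidth=16cm]{geometry}
\usepackage{lmodern}
\usepackage{amssymb,amsfonts,amsthm,amsmath}
\usepackage[english]{babel}
\usepackage[pdfborder={0 0 0}]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\ind}[1]{\mathbf{1}_{\{#1\}}}
\renewcommand{\bar}[1]{\overline{#1}}
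\DeclareMathOperator{\Var}{Var}

\title{Maximal displacement in a Gaussian branching random walk\\ on an arbitrary tree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We study a branching random walk whose genealogy is an arbitrary tree, and whose displacements are independent Gaussian variables with arbitrary means and variances. We prove that the first moment method with a barrier is always sharp: the probability that some individual exceeds a prescribed level is within a universal factor of the smallest mean number of first crossings of a barrier. The maximal displacement is therefore located by an optimal stopping problem, up to a universal multiple of its own standard deviation. For centred displacements, we also show that its mean equals the value of an explicit optimization problem under entropy constraints, up to a universal multiple of the largest standard deviation of a position. This is the majorizing measure theorem for these processes, with leading constant one.
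\end{abstract}

\section{Introduction}

A branching random walk describes a population on the real line, in which each child is placed at a random distance from its parent. When all individuals reproduce in the same way, the position $M_n$ of the rightmost individual of generation $n$ is well understood. Its speed was found by Hammersley \cite{Ham}, Kingman \cite{Kin} and Biggins \cite{Big}. Its logarithmic correction is due to Hu and Shi \cite{HuS} and to Addario-Berry and Reed \cite{ABR}, and its limit law to A\"id\'ekon \cite{Aid}.

When the reproduction changes with time, the correction becomes very sensitive to the environment. Fang and Zeitouni \cite{FaZ} showed that its coefficient jumps in the presence of a single change of variance. Mallein \cite{Mal} computed it for any finite number of interfaces, starting from an optimization problem under constraints; see also Ouimet \cite{Oui}. Smooth environments lead to corrections of order $n^{1/3}$ \cite{Mal2}, and Maillard and Zeitouni \cite{MaZ} reached bounded precision for branching Brownian motion with decreasing variance. Yet other corrections appear in nearly homogeneous environments \cite{ABGH}, in random environments \cite{MaM,Kri}, and when the reproduction depends on a type \cite{BeM,MaR}.

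Most of these results follow a strategy that goes back to Bramson \cite{Bra}. One guesses a barrier, and bounds $M_n$ from above by the mean number of individuals that cross it for the first time. One then shows, by a second moment computation adapted to the model, that nothing has been lost. The barriers and the answers differ from one model to the next, but the truncated first moment keeps giving the right result. It is natural to ask whether this is a general fact.

In this article we prove that it is, for Gaussian displacements. The tree is arbitrary, each individual has its own mean and variance, and the loss is at most a universal factor. We then extend the optimization problem of \cite{Mal} to arbitrary trees, and bound the difference between its value and the mean of the maximum.

Much less was known on general trees. Lyons and Pemantle \cite{LyP} and Benjamini and Peres \cite{BeP} related the speeds of a tree-indexed walk to dimensions of the tree. The theorems of Fernique \cite{Fer} and Talagrand \cite{Tal} give the mean of the maximum up to a multiplicative constant. Lyons \cite{Lyo} proved that the \emph{second} moment method is sharp for percolation on any tree, a result extended to Markov chains in \cite{BPP}. The first moment method is not sharp in that setting, and criteria in terms of capacity and of Hausdorff measure leave a gap in general; see \cite{PeP} for tree-indexed walks. The recursion that computes our optimal barrier is an analogue, on a tree, of the free boundary versions of the Fisher--KPP equation. In a homogeneous medium these are known to have the same logarithmic shift as the usual equation \cite{BBD,BPT}.

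Throughout the article, $C$ denotes a universal constant whose value may change from one occurrence to the next. We write $\Phi$ for the standard Gaussian distribution function, and $X_n=O_\P(1)$ if the sequence $(X_n)$ is tight. The model is defined in Section \ref{subsec:model}, and the results are stated in Section \ref{subsec:results}.

\subsection{Definition of the model and notation}
\label{subsec:model}

Let $\T$ be a finite or countable tree with root $\emptyset$. For $u\in\T$, we write $|u|$ for its generation, $u_k$ for its ancestor in generation $k$, $\pi u$ for its parent and $\Omega(u)$ for the set of its children. We write $v<u$ if $v$ is a strict ancestor of $u$. A leaf is an individual without children.

Let $(\xi_u,u\neq\emptyset)$ be independent Gaussian variables, with arbitrary means and with variances $\sigma_u^2>0$. The position of $u$ is
\[
 V(u)=\xi_{u_1}+\cdots+\xi_{u_{|u|}},\qquad V(\emptyset)=0 .
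\]
If $\T$ is finite, we always assume that the root is not a leaf, and the maximal displacement is
\[
 M=\max\{V(\ell):\ell\text{ is a leaf of }\T\}.
\]
Random genealogies and random environments fit in this framework after conditioning on the tree, the means and the variances.

A \emph{target} is a function $f:\T\to\R\cup\{+\infty\}$. We are interested in the event
\[
 \calA_f=\{\exists u\in\T: V(u)\geq f(u)\}.
\]
A \emph{barrier} for $f$ is a function $b:\T\to[-\infty,+\infty]$ such that $b\leq f$. We say that $u$ is a \emph{first crossing} if $V(u)\geq b(u)$ and $V(v)<b(v)$ for all $v<u$. Let $N_b$ be the number of first crossings. Since $N_b\geq1$ on $\calA_f$, we have
\begin{equation}
 \label{eqn:defB}
 \P(\calA_f)\leq\calB(f):=\inf_{b\leq f}\E(N_b).
\end{equation}
This is the best bound that the barrier method can give. It only involves the law of one line of descent at a time.

\subsection{Main results}
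\label{subsec:results}

\subsubsection{The tail of the maximal displacement}

Our main result is the converse of \eqref{eqn:defB}.

\begin{theorem}
\label{thm:main}
There is a universal constant $C_1$ such that, for every tree, every choice of means and variances and every target $f$,
\[
 \P(\calA_f)\leq\calB(f)\leq C_1\,\P(\calA_f).
\]
\end{theorem}

For a finite tree, let $f_y$ be the target equal to $y$ on the leaves and to $+\infty$ elsewhere, so that $\calA_{f_y}=\{M\geq y\}$. We define the \emph{first moment threshold}
\[
 m^*=\inf\{y\in\R:\calB(f_y)\leq1/2\}.
\]

\begin{corollary}
\label{cor:location}
For every finite tree, $|\E M-m^*|\leq C\sqrt{\Var M}$. Moreover, consider any sequence of such models, with maxima $M_n$ and thresholds $m_n^*$. If $M_n-a_n$ is tight for some real sequence $(a_n)$, then
\[
 M_n=m_n^*+O_\P(1).
\]
\end{corollary}

Theorem \ref{thm:main} also gives a way to prove lower bounds without any estimate on pairs of individuals. Let $\mathbf P$ be a probability measure on pairs $(w,\mathbf x)$, where $w\in\T$ and $\mathbf x=(0,x_1,\ldots,x_{|w|})$ is a path such that $x_{|w|}\geq f(w)$. We say that $\mathbf P$ is \emph{$K$-spread} if, for every $u\in\T$ and every Borel set $E$,
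\[
 \mathbf P\big(u\leq w,\ (x_k)_{k\leq|u|}\in E\big)\leq K\,\P\big((V(u_k))_{k\leq|u|}\in E\big).
\]

\begin{corollary}
\label{cor:spread}
If there exists a $K$-spread measure, then $\P(\calA_f)\geq 1/(C_1K)$.
\end{corollary}

The terminology is borrowed from the work on expectation thresholds for increasing families of sets \cite{FKNP,PaP}. Theorem \ref{thm:main} can be read as a statement of the same kind for Gaussian trees, in which no logarithm is lost. The proofs are unrelated.

\subsubsection{The optimization problem}

The threshold $m^*$ is the solution of an optimal stopping problem, which has no closed form in general. With a coarser precision, we obtain an explicit formula. Assume that $\T$ is finite and that the displacements are centred. Given a probability measure $\nu$ on the leaves, let $\nu(u)$ be the mass of the leaves $\ell\geq u$. For a leaf $\ell$ we set
\begin{equation}
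 \label{eqn:defGamma}
 \Gamma_\nu(\ell)=\sup\Bigg\{\sum_{k=1}^{|\ell|}x_k\ :\ \forall k\leq|\ell|,\ \sum_{j=1}^k\frac{x_j^2}{2\sigma_{\ell_j}^2}\leq\log\frac1{\nu(\ell_k)}\Bigg\},
 \qquad \gamma=\inf_\nu\max_\ell\Gamma_\nu(\ell),
\end{equation}
where the infimum is over measures that charge every leaf. The constraint says that the cost of a path never exceeds the entropy available to it. This is the problem of \cite{Mal}, posed along each branch, with $1/\nu(\ell_k)$ in place of the size of generation $k$.

\begin{theorem}
\label{thm:formula}
For every finite tree with centred displacements, writing $\sigma^2=\max_{u}\Var V(u)$, we have
\[
 |\E M-\gamma|\leq C\sigma .
\]
\end{theorem}

The majorizing measure theorem \cite{Fer,Tal} determines $\E M$ up to a constant factor. Theorem \ref{thm:formula} gives $\E M\sim\gamma$ as soon as $\gamma/\sigma\to+\infty$. For example, on any tree of height $n$ with standard Gaussian displacements, $M=\gamma+O_\P(1)\sqrt n$. To our knowledge, such a formula was only available for trees with a regular structure, as in \cite{BoK,Mal,Mal2}. The order of the error cannot be improved in general: for a root with two children of variance $\sigma^2$, we have $\E M=\sigma/\sqrt\pi$ and $\gamma=\sigma\sqrt{2\log 2}$.

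\subsubsection{Heuristics for the proof}

Let $e^{-U}$ be the probability that no descendant of an individual reaches the target, as a function of its position. The function $U$ is additive at branching points. Along the edges it solves the backward heat equation up to the quadratic term $\frac12(\partial_xU)^2$. A barrier can remove the individuals for which $U\geq\delta$. For the others the quadratic term is small, but its effect might accumulate along a line of descent. This is what happens for critical percolation.

To rule this out, we compare two speeds at each point: a speed $s$, read from the past, at which lines of descent arrive there, and a speed $\theta$, read from the future, at which they should leave. The function $\theta/(s+\theta)$ is bounded, convex in $s$ and concave in $\theta$. Its integral therefore decreases under the linear evolution, at branching points and under the killing, so its total dissipation is bounded whatever the size of the tree. The second step is an interpolation inequality, by which this dissipation controls the quadratic term. The first computation is in the spirit of the classical one for the Fisher information along the heat flow.

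\medskip

The article is organized as follows. Section \ref{sec:recursions} introduces the recursions satisfied by $\calB(f)$ and $\P(\calA_f)$. Section \ref{sec:estimates} contains the monotonicity formula and the interpolation inequality. We prove Theorem \ref{thm:main} and its corollaries in Section \ref{sec:tail}, and Theorem \ref{thm:formula} in Section \ref{sec:optimization}. Section \ref{sec:time} returns to time-inhomogeneous environments and discusses the assumptions.

\section{Backward recursions on the tree}
\label{sec:recursions}

\subsection{The optimal barrier}

Consider the recursion
\begin{equation}
 \label{eqn:bellman}
 \phi_u(x)=\begin{cases}
 1&\text{if }x\geq f(u),\\
 \min\Big(1,\sum_{v\in\Omega(u)}\E\,\phi_v(x+\xi_v)\Big)&\text{otherwise.}
 \end{cases}
\end{equation}
On a finite tree it has a unique solution, and each $\phi_u$ is non-decreasing. The solution increases with the tree. On an infinite tree, we define $\phi$ as the limit along finite subtrees increasing to $\T$. By monotone convergence, it still solves \eqref{eqn:bellman}.

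\begin{lemma}
\label{lem:bellman}
We have $\calB(f)=\phi_\emptyset(0)$.
\end{lemma}

\begin{proof}
Let $b$ be a barrier on a finite tree. Given that $V(u)=x$ and that no strict ancestor of $u$ has crossed $b$, the mean number of first crossings $v\geq u$ is at least $\phi_u(x)$, by induction from the leaves. Hence $\E(N_b)\geq\phi_\emptyset(0)$. This extends to infinite trees by exhaustion.

If $\phi_\emptyset(0)=1$, equality is reached with $b(\emptyset)=-\infty$. Otherwise, set $b(\emptyset)=f(\emptyset)>0$ and $b(u)=\inf\{x:\phi_u(x)=1\}$ for $u\neq\emptyset$. Below $b(u)$, we have $\phi_u(x)=\sum_{v\in\Omega(u)}\E\,\phi_v(x+\xi_v)$. As $V(u)$ has no atom, $\phi_u(V(u))=1$ a.s.\ on $\{V(u)\geq b(u)\}$. Iterating $n$ times shows that $\phi_\emptyset(0)$ is at least the mean number of first crossings in the first $n$ generations. Therefore $\E(N_b)\leq\phi_\emptyset(0)$.
\end{proof}

\begin{lemma}
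\label{lem:reduction}
It is enough to prove $\phi_\emptyset(0)\leq C_1\P(\calA_f)$ under the assumption
\begin{equation}
 \label{eqn:reduced}
 \T\text{ is finite, the displacements are centred, and $f$ is finite exactly on the leaves.}
\end{equation}
\end{lemma}

\begin{proof}
By the definition of $\phi$ we can take $\T$ finite, and we centre the displacements by subtracting $\E V$ from $f$. The case $f\equiv+\infty$ is trivial. Otherwise, to each $u$ with $f(u)<+\infty$ we attach two new leaves, with target $f(u)$ and with centred displacements of variance $\epsilon$. We set the target to $+\infty$ on the old individuals, and delete those that have no new leaf among their descendants. The new model satisfies \eqref{eqn:reduced}.

If $x\geq f(u)$, each of the two new children of $u$ contributes at least $1/2$ to the sum in \eqref{eqn:bellman}. By induction, the new solution is at least the old one. As $\epsilon\to0$, the upper limit of the probability of reaching the new target is at most $\P(\calA_f)$.
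\end{proof}

\subsection{The probability of missing the target}

Assume \eqref{eqn:reduced}, and let $\T^\circ$ be the set of individuals that are not leaves. We see the edge from $\pi u$ to $u$ as a time interval $[0,\sigma_u^2]$, with the convention $\sigma_\emptyset=0$. Let $B$ be a standard Brownian motion, independent of $V$. For $t\in[0,\sigma_u^2]$ we define $U_u(t,x)$ by
\[
 e^{-U_u(t,x)}=\P\Big(x+B_{\sigma_u^2-t}+V(\ell)-V(u)<f(\ell)\text{ for every leaf }\ell\geq u\Big).
\]
In particular $\P(\calA_f)=1-e^{-U_\emptyset(0,0)}$. From now on, primes denote derivatives in $x$. For $u\in\T^\circ$, the independence of the subtrees and the heat equation for $e^{-U_u}$ give
\begin{equation}
 \label{eqn:U}
 U_u(\sigma_u^2,\cdot)=\sum_{v\in\Omega(u)}U_v(0,\cdot),\qquad
 \partial_tU_u+\tfrac12U_u''=\tfrac12(U_u')^2 .
\end{equation}
Moreover, $U_u$ is smooth on $[0,\sigma_u^2]\times\R$, since $e^{-U_u(\sigma_u^2,\cdot)}$ is a finite product of Gaussian convolutions of bounded functions.

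We need a convexity property of these functions. The function $G(z)=-\log\Phi(-z)$ satisfies $G,G',G''>0$. The ratio $(G')^2/(GG'')$ tends to $1$ at $-\infty$ and to $2$ at $+\infty$, so it is bounded by a constant $C_0$. We say that a smooth function $U:\R\to(0,+\infty)$ is \emph{admissible} if $U(-\infty)=0$, if $U(x)=O(x^2)$ at $+\infty$, and if
\begin{equation}
 \label{eqn:admissible}
 (U')^2\leq C_0\,U\,U''.
\end{equation}
Such a function is convex, with $U'>0$, $U''>0$ and $U'(x)\leq U(x+1)$.

\begin{lemma}
\label{lem:ehrhard}
The function $U_u(t,\cdot)$ is admissible if $u\in\T^\circ$, or if $u$ is a leaf and $t=0$. The quadratic bound is uniform in $t$.
\end{lemma}

\begin{proof}
Ehrhard's inequality \cite{Ehr} states that, for a Gaussian measure $g$ on $\R^d$, convex sets $E_0,E_1$ and $\lambda\in[0,1]$,
\[
 \Phi^{-1}\big(g((1-\lambda)E_0+\lambda E_1)\big)\geq(1-\lambda)\Phi^{-1}(g(E_0))+\lambda\Phi^{-1}(g(E_1)).
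\]
The event that defines $U_u(t,x)$ is given by linear inequalities in $x$ and the Gaussian variables. Hence $U_u(t,\cdot)=G\circ\psi$ for a convex function $\psi$, and
\[
 U''=G''(\psi)(\psi')^2+G'(\psi)\psi''\geq G''(\psi)(\psi')^2\geq\frac{(U')^2}{C_0U}.
\]
The limit at $-\infty$ is clear. For the quadratic bound, note that the event holds if $\xi_\ell<f(\ell)-x$ for every leaf $\ell\geq u$ and all other increments are non-positive.
\end{proof}

\section{Some estimates for a killed Brownian motion}
\label{sec:estimates}

In this section, $U$ is an admissible function, and $p$ is a smooth positive function bounded by a multiple of a Gaussian density. In the application, $p$ is the density of a killed Brownian motion. We set
\[
 q(x)=\int_x^{+\infty}p,\qquad a=U',\qquad \mu=qa,\qquad s=\frac pq,\qquad\theta=\frac{a'}a .
\]
All these functions are positive. We have $\mu'=(\theta-s)\mu$, and \eqref{eqn:admissible} reads
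\begin{equation}
 \label{eqn:atheta}
 a\leq C_0U\theta .
\end{equation}
We also introduce
\[
 F=\frac\theta{s+\theta},\qquad D=\frac{\theta (s')^2+s(\theta')^2}{(s+\theta)^3}.
\]
By the Cauchy--Schwarz inequality,
\begin{equation}
 \label{eqn:cs}
 \frac{\theta|s'|+s|\theta'|}{(s+\theta)^2}\leq\sqrt D,\qquad\text{and in particular}\qquad|F'|\leq\sqrt D .
\end{equation}
The following integrals over $\R$ are the main quantities of the proof:
\begin{gather*}
 \calM=\int pU=\int\mu,\qquad \calE=\int pa^2=2\int qa^2\theta,\qquad\calR=\int pUa^2,\\
 \Lambda=\int\mu F,\qquad\calD=\int\mu D .
\end{gather*}
The two identities are integrations by parts. In the same way $\int\mu\theta=\int pa$. All these integrals are finite, except possibly $\calD$. We write $\calM(p,U)$ and $\Lambda(p,U)$ when the functions need to be specified.

We use cutoff functions $\zeta=\zeta_0(\cdot/L)$ with $L\to+\infty$, where $\zeta_0:\R\to[0,1]$ is smooth, compactly supported and equal to $1$ near $0$.

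\subsection{A monotonicity formula}

We begin with the behaviour of $\Lambda$ at a branching point.

\begin{lemma}
\label{lem:branching}
We have $0\leq\Lambda\leq\calM$. If $U=U_1+\cdots+U_d$ and all these functions are admissible, then
\[
 \sum_i\calM(p,U_i)=\calM(p,U),\qquad\sum_i\Lambda(p,U_i)\leq\Lambda(p,U).
\]
\end{lemma}

\begin{proof}
The first claim follows from $0\leq F\leq1$, and $\calM$ is linear in $U$. We have $\mu F=q\,(1/U'+s/U'')^{-1}$. For fixed $q$ and $s$, this is a concave function of $(U',U'')$, homogeneous of degree one. It is therefore superadditive.
\end{proof}

We turn to the evolution along an edge.

\begin{lemma}
\label{lem:monotone}
Let $U$, $p$ and $\omega$ be smooth functions on $[0,T]\times\R$. Assume that $U(t,\cdot)$ and $p(t,\cdot)$ are as above, with bounds uniform in $t$, and that $\omega\geq0$ is non-decreasing in $x$, with at most polynomial growth. If
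\[
 \partial_tU+\tfrac12U''=\tfrac12a^2\quad\text{and}\quad\partial_tp=\tfrac12p''-\omega p,
\]
then
\[
 \Lambda(T)+\frac14\int_0^T\calD\,dt\leq\Lambda(0)+\int_0^T\Big(\frac32\calE+\frac{C_0}2\calR\Big)dt .
\]
\end{lemma}

\begin{proof}
Let $\bar\omega(x)=q(x)^{-1}\int_x^{+\infty}\omega p$. As $\omega$ is non-decreasing, we have $\bar\omega\geq\omega\geq0$ and $\bar\omega'=s(\bar\omega-\omega)\geq0$. The functions $q$ and $a$ solve
\[
 \partial_tq=\tfrac12q''-\bar\omega q,\qquad\partial_ta=-\tfrac12a''+aa'.
\]
Since $s=-(\log q)'$ and $\theta=(\log a)'$, we deduce
\begin{align*}
 \partial_ts&=\tfrac12s''-ss'+\bar\omega',\\
 \partial_t\theta&=-\tfrac12\theta''-\theta\theta'+a(\theta^2+\theta'),\\
 \partial_t\mu&=-\tfrac12\big(\mu(s+\theta)\big)'+\mu(a\theta-\bar\omega).
\end{align*}
Regarding $F$ as a function of $(s,\theta)$, its partial derivatives are
\[
 F_s=\frac{-\theta}{(s+\theta)^2},\quad F_\theta=\frac s{(s+\theta)^2},\quad F_{ss}=\frac{2\theta}{(s+\theta)^3},\quad F_{\theta\theta}=\frac{-2s}{(s+\theta)^3}.
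\]
We write $\partial_t(\mu F)=\mathrm{I}+\mathrm{II}$, where $\mathrm{II}$ collects the contributions of the last term of each of the three equations.

Using $(s+\theta)F=\theta$ and $\mu'=(\theta-s)\mu$, we have
\begin{align*}
 \mathrm I&=-\tfrac12F\big(\mu(s+\theta)\big)'+\mu F_s\big(\tfrac12s''-ss'\big)-\mu F_\theta\big(\tfrac12\theta''+\theta\theta'\big)\\
 &=-\tfrac12(\mu\theta)'+\tfrac12F_s\,(\mu s')'-\tfrac12F_\theta\,(\mu\theta')'\\
 &=-J'-\tfrac12\mu\big(F_{ss}(s')^2-F_{\theta\theta}(\theta')^2\big)=-J'-\mu D,
\end{align*}
where $J=\frac12\mu(\theta-F_ss'+F_\theta\theta')$. The two terms containing $F_{s\theta}$ cancel in the last line. By \eqref{eqn:cs}, we have $|J|\leq\frac12\mu(\theta+\sqrt D)$.

Since $F\geq0$ and $F_s\leq0$, the terms due to the killing are non-positive. Therefore
\[
 \mathrm{II}=\mu F(a\theta-\bar\omega)+\mu F_s\bar\omega'+\mu F_\theta a(\theta^2+\theta')
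 \leq qa^2\theta+pa^2+\mu\frac{sa|\theta'|}{(s+\theta)^2}.
\]
By Young's inequality and \eqref{eqn:atheta}, the last term is at most
\[
 \frac\mu2\,\frac{s(\theta')^2}{(s+\theta)^3}+\frac12\,\frac{pa^3}{s+\theta}\leq\frac12\mu D+\frac{C_0}2pUa^2 .
\]
We have obtained
\[
 \partial_t(\mu F)+J'\leq-\tfrac12\mu D+qa^2\theta+pa^2+\tfrac{C_0}2pUa^2 .
\]
We multiply by $\zeta^2$ and integrate over $[0,T]\times\R$. The flux is controlled by
\[
 |2J\zeta\zeta'|\leq\tfrac14\mu D\zeta^2+\mu\theta|\zeta'|+\mu(\zeta')^2 .
\]
As $\mu$ and $\mu\theta$ are integrable, the last two terms disappear when $L\to+\infty$. Fatou's lemma concludes the proof.
\end{proof}

\subsection{An interpolation inequality}

The next lemma shows that the dissipation $\calD$ controls the quadratic term $\calE$. The integrand of $\calR$ has one more factor $U$ than that of $\calE$, which will provide a small constant.

\begin{lemma}
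\label{lem:interpolation}
We have $\calE^2\leq C\,\calD\,\calR$.
\end{lemma}

\begin{proof}
We may assume that $\calD<+\infty$. Let $E=\{s\geq\frac32\theta\}=\{F\leq\frac25\}$. On $E$ we have $q\theta\leq p$, so \eqref{eqn:atheta} gives
\begin{equation}
 \label{eqn:cubic}
 \int_Eqa^3\leq C_0\calR .
\end{equation}

We first prove that
\begin{equation}
 \label{eqn:hardy}
 \int_E\mu\theta^2\leq C\calD .
\end{equation}
Where $s\geq\theta$, we have $|\theta'|\leq\sqrt2(s+\theta)\sqrt D$, hence $|(\theta F)'|\leq3\theta\sqrt D$ by \eqref{eqn:cs}. Let $\chi$ be a fixed smooth function of $F$ with values in $[0,1]$, equal to $1$ if $F\leq\frac25$ and to $0$ if $F\geq\frac49$. On the support of $\chi$, we have $s\geq\theta$ and $(s-\theta)\theta F=\theta^2(1-2F)\geq\theta^2/9$. Integrating by parts with $\mu'=-(s-\theta)\mu$, we obtain
\[
 \frac19\int\mu\theta^2\chi^2\zeta^2\leq\int\mu\,(\theta F\chi^2\zeta^2)'
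 \leq C\int\mu\theta\chi\zeta\sqrt D+2\|\zeta'\|_\infty\int\mu\theta .
\]
By Young's inequality, $\int\mu\theta^2\chi^2\zeta^2\leq C\calD+C\|\zeta'\|_\infty\int\mu\theta$, and \eqref{eqn:hardy} follows as $L\to+\infty$.

The Cauchy--Schwarz inequality, \eqref{eqn:cubic} and \eqref{eqn:hardy} now give
\[
 \int_Eqa^2\theta\leq\Big(\int_E\mu\theta^2\Big)^{1/2}\Big(\int_Eqa^3\Big)^{1/2}\leq C\sqrt{\calD\calR}.
\]

It remains to integrate over $E^c$. Let $\eta$ be a fixed smooth function of $F$ with values in $[0,1]$, equal to $1$ if $F\geq\frac25$ and to $0$ if $F\leq\frac4{11}$. On its support we have $s\leq\frac74\theta$, hence
\[
 (qa^2)'=(2\theta-s)qa^2\geq\tfrac14qa^2\theta .
\]
The derivative $\eta'$ vanishes outside $E$, and $|\eta'|\leq C\sqrt D$ by \eqref{eqn:cs}. As $qa^2$ tends to $0$ at $\pm\infty$,
\[
 \frac14\int_{E^c}qa^2\theta\leq\int(qa^2)'\eta=-\int qa^2\eta'
 \leq C\Big(\int\mu D\Big)^{1/2}\Big(\int_Eqa^3\Big)^{1/2}\leq C\sqrt{\calD\calR}.
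\]
We conclude using $\calE=2\int qa^2\theta$.
\end{proof}

\section{Bounds on the tail of the maximal displacement}
\label{sec:tail}

In this section we prove Theorem \ref{thm:main}. By Lemmas \ref{lem:bellman} and \ref{lem:reduction}, we can assume \eqref{eqn:reduced}. We kill individuals once their chance of success is no longer small, and show that this makes the quadratic term in \eqref{eqn:U} harmless.

\subsection{A soft barrier}

Let $\delta\in(0,1)$ be a constant to be chosen. Let $h:\R_+\to[0,1]$ be smooth and non-decreasing, equal to $0$ on $[0,\frac12]$ and to $1$ on $[1,+\infty)$. For $u\in\T^\circ$, we define the killing rate
\[
 \omega_u=\delta^{-1}(U_u')^2\,h(U_u/\delta).
\]
It is non-decreasing in $x$, because $U_u$ is increasing and convex.

Let $p_\emptyset$ be a centred Gaussian density. We start a Brownian motion with this law, run it along each line of descent, and kill it at rate $\omega_u$ on the edge leading to $u$. Its density solves
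\[
 p_u(0,\cdot)=p_{\pi u}(\sigma_{\pi u}^2,\cdot)\quad(u\neq\emptyset),\qquad
 \partial_tp_u=\tfrac12p_u''-\omega_up_u\quad(u\in\T^\circ).
\]
By the Feynman--Kac formula and parabolic regularity, $p_u$ is smooth, positive and bounded by the density of the Brownian motion without killing. Together with Lemma \ref{lem:ehrhard}, this shows that the results of Section \ref{sec:estimates} apply to $(p_u,U_u,\omega_u)$.

In addition to $\calE$, $\calR$ and $\calD$, we consider the killed mass $\calK=\int\omega pU$. For each of these four quantities, a bar denotes the total over the tree, for example
\[
 \bar\calE=\sum_{u\in\T^\circ}\int_0^{\sigma_u^2}\calE\big(p_u(t),U_u(t)\big)\,dt .
\]
The totals $\bar\calE$, $\bar\calR$ and $\bar\calK$ are finite, since $\T$ is finite. Finally, we set
\[
 \calM_0=\calM\big(p_\emptyset,U_\emptyset(0)\big),\qquad\calM_1=\sum_{\ell\text{ leaf}}\calM\big(p_\ell(0),U_\ell(0)\big).
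\]

\begin{lemma}
\label{lem:mass}
There is a universal choice of $\delta$ for which $\bar\calK+\calM_1\leq\frac32\calM_0$.
\end{lemma}

\begin{proof}
By It\^o's formula and \eqref{eqn:U}, we have $\frac d{dt}\calM=\frac12\calE-\calK$ along an edge. As $\calM$ is additive at branching points, summing over the tree gives
\begin{equation}
 \label{eqn:balance}
 \bar\calK+\calM_1=\calM_0+\tfrac12\bar\calE .
\end{equation}
We thus have to prove that $\bar\calE\leq\calM_0$.

Where $U\leq\delta$, we have $pUa^2\leq\delta pa^2$. Where $U\geq\delta$, we have $pUa^2=\delta\,\omega pU$. With \eqref{eqn:balance}, this yields
\[
 \bar\calR\leq\delta(\bar\calE+\bar\calK)\leq\tfrac32\delta\,(\calM_0+\bar\calE).
\]
Next, we sum the inequality of Lemma \ref{lem:monotone} over $u\in\T^\circ$. By Lemma \ref{lem:branching}, the value of $\Lambda$ at the end of an edge is at least the sum of its values at the start of the following edges. Moreover $\Lambda$ is non-negative, and at most $\calM_0$ at the root. Therefore
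\[
 \tfrac14\bar\calD\leq\calM_0+\tfrac32\bar\calE+\tfrac{C_0}2\bar\calR\leq C(\calM_0+\bar\calE).
\]
By Lemma \ref{lem:interpolation} and the Cauchy--Schwarz inequality,
\[
 \bar\calE\leq C\sqrt{\bar\calD\,\bar\calR}\leq C\sqrt\delta\,(\calM_0+\bar\calE),
\]
where $C$ does not depend on $\delta$. We choose $\delta$ such that $C\sqrt\delta\leq\frac12$. Since $\bar\calE$ is finite, we obtain $\bar\calE\leq\calM_0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

We extend the solution of \eqref{eqn:bellman} to the edges by setting $\phi_u(t,x)=\E\,\phi_u(x+B_{\sigma_u^2-t})\in[0,1]$. Let $u\in\T^\circ$. By the Feynman--Kac formula,
\[
 \int p_u(0)\phi_u(0)=\int p_u(\sigma_u^2)\phi_u(\sigma_u^2)+\int_0^{\sigma_u^2}\!\!\int\omega_up_u\phi_u\,dx\,dt .
\]
By \eqref{eqn:bellman}, we have $\phi_u(\sigma_u^2,\cdot)\leq\sum_{v\in\Omega(u)}\phi_v(0,\cdot)$. On the support of $\omega_u$, we have $\phi_u\leq1\leq2U_u/\delta$. For a leaf $\ell$, we have $\phi_\ell(0,\cdot)=1-e^{-U_\ell(0,\cdot)}\leq U_\ell(0,\cdot)$. Summing over the tree and applying Lemma \ref{lem:mass}, we obtain
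\[
 \int p_\emptyset\phi_\emptyset\leq\frac2\delta\bar\calK+\calM_1\leq\frac3\delta\int p_\emptyset\,U_\emptyset(0,\cdot).
\]
The functions $\phi_\emptyset$ and $U_\emptyset(0,\cdot)$ are continuous, with at most quadratic growth. Letting the variance of $p_\emptyset$ tend to $0$ gives $\phi_\emptyset(0)\leq\frac3\delta U_\emptyset(0,0)$. As $\phi_\emptyset\leq1$, we conclude that
\[
 \phi_\emptyset(0)\leq\frac3\delta\min\big(1,U_\emptyset(0,0)\big)\leq\frac6\delta\big(1-e^{-U_\emptyset(0,0)}\big)=\frac6\delta\,\P(\calA_f).
\]
This proves the theorem, with $C_1=6/\delta$.\qed

\subsection{Proof of the corollaries}

\begin{proof}[Proof of Corollary \ref{cor:location}]
Let $\phi$ be the solution of \eqref{eqn:bellman} for the target $f_0$. By translation, $\calB(f_y)=\phi_\emptyset(-y)$. This function of $y$ is continuous, and decreases from $1$ to $0$. Hence $\calB(f_{m^*})=\frac12$, and Theorem \ref{thm:main} gives
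\[
 \frac1{2C_1}\leq\P(M\geq m^*)\leq\frac12 .
\]
The first claim follows from Chebyshev's inequality. If $M_n-a_n$ is tight, the same bounds force $m_n^*-a_n$ to be bounded.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:spread}]
Let $b$ be a barrier. Under $\mathbf P$, the path $\mathbf x$ ends above $b(w)$, so it crosses $b$ for the first time at some $u\leq w$. For a given $u$, this has probability at most $K\,\P(u\text{ is a first crossing})$. Summing over $u$ gives $1\leq K\,\E(N_b)$. Thus $\calB(f)\geq1/K$, and Theorem \ref{thm:main} applies.
\end{proof}

\section{The optimization problem}
\label{sec:optimization}

In this section we prove Theorem \ref{thm:formula}. By scaling, we assume that $\sigma=1$. We interpolate $V$ by a Brownian motion along each edge. The line of descent of a leaf $\ell$ then carries a standard Brownian motion $(X_t,t\leq T)$, where $T=\Var V(\ell)\leq1$. It passes through $V(\ell_k)$ at time $t_k=\Var V(\ell_k)$.

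\subsection{The optimal path}

Fix $\nu$ and $\ell$. Let $H(0)=0$, and $H(t)=\log(1/\nu(\ell_k))$ for $t\in(t_{k-1},t_k]$. By Jensen's inequality on each edge, $\Gamma_\nu(\ell)$ is the supremum of $\int_0^T\alpha$ over the functions $\alpha$ such that $\frac12\int_0^t\alpha^2\leq H(t)$ for all $t$.

Let $\widehat H$ be the greatest convex minorant of $H$. We write $\widehat H(t)=\frac12\int_0^t\vartheta^2$, where $\vartheta\geq0$ is a non-decreasing step function. We have $\widehat H=H$ at $0$, at $T$ and at the jump times of $\vartheta$. The following fact is classical; see \cite{BoK} and \cite{Mal}.

\begin{lemma}
\label{lem:optimal}
We have $\Gamma_\nu(\ell)=\int_0^T\vartheta$.
\end{lemma}

\begin{proof}
The function $\vartheta$ satisfies the constraint. Let $\alpha$ be another such function, and let $\vartheta_\epsilon=\max(\vartheta,\epsilon)$. We have $\int_0^t\alpha^2\leq\int_0^t\vartheta^2$ at $T$ and at the jump times of $\vartheta$. A summation by parts against the non-increasing weight $1/\vartheta_\epsilon$ gives
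\[
 \int_0^T\alpha\leq\int_0^T\Big(\frac{\vartheta_\epsilon}2+\frac{\alpha^2}{2\vartheta_\epsilon}\Big)\leq\int_0^T\Big(\frac{\vartheta_\epsilon}2+\frac{\vartheta^2}{2\vartheta_\epsilon}\Big)\leq\int_0^T\vartheta_\epsilon .
\]
We let $\epsilon\to0$.
\end{proof}

\subsection{Upper bound}

The optimal path depends on the leaf. We approximate it by a member of a countable family, and apply a union bound.

\begin{lemma}
\label{lem:upper}
For every $\nu$, we have $\E M\leq\max_\ell\Gamma_\nu(\ell)+C$.
\end{lemma}

\begin{proof}
Let $\mathbb D_j$ be the set of rational numbers of $[0,1]$ with denominator at most $j^3$, and let $c_j=\sum_{i\leq j}\log(2\,\#\mathbb D_i)$. Consider a sequence $0=r_0\leq r_1\leq\cdots\leq r_j$ with $r_i\in\mathbb D_i$, and a leaf $\ell$. Writing $\bar r_i=\min(r_i,T)$, we set
\[
 I_j=\sum_{i=1}^j\Big(i^2\big(X_{\bar r_i}-X_{\bar r_{i-1}}\big)-\frac{i^4}2(\bar r_i-\bar r_{i-1})\Big),
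\]
so that $\E(e^{I_j})=1$. This variable depends on $\ell$ only through the point of the tree reached at time $\bar r_j$. These points partition the leaves into sets of $\nu$-mass $e^{-H(\bar r_j)}$. Let $x\geq0$. By Markov's inequality and a union bound, with probability at least $1-\sum_{j\geq1}2^{-j}e^{-x}=1-e^{-x}$ we have
\begin{equation}
 \label{eqn:union}
 I_j\leq H(\bar r_j)+c_j+x\quad\text{for all $j\geq1$, all sequences and all leaves.}
\end{equation}

We work on this event, and fix a leaf. Let $\tau_0=0$ and $\tau_j=\sup\{t\leq T:\vartheta(t)\leq j^2\}$, with $\sup\emptyset=0$. Then $H(\tau_j)=\widehat H(\tau_j)$, and $(j-1)^2\leq\vartheta\leq j^2$ on $(\tau_{j-1},\tau_j)$. Let $n$ be the first index with $\tau_n=T$. For $j<n$, let $r_j$ be the largest element of $\mathbb D_j$ that does not exceed $\tau_j$, and let $r_n=1$. We have $0\leq\tau_j-\bar r_j\leq j^{-3}$ and $\bar r_n=T$. With $I_0=0$,
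\[
 V(\ell)=\sum_{j=1}^n\frac{I_j-I_{j-1}}{j^2}+\sum_{j=1}^n\frac{j^2}2(\bar r_j-\bar r_{j-1}).
\]
By \eqref{eqn:union}, $I_j\leq\widehat H(\tau_j)+c_j+x$. A summation by parts bounds the first sum by
\[
 \sum_{j=1}^n\int_{\tau_{j-1}}^{\tau_j}\frac{\vartheta^2}{2j^2}+\sum_{j\geq1}\frac{\log(2\,\#\mathbb D_j)}{j^2}+x .
\]
The second sum is at most $\sum_{j\leq n}\frac{j^2}2(\tau_j-\tau_{j-1})+\sum_{j\geq1}(2j+1)j^{-3}$. Both infinite series converge. Finally, on $(\tau_{j-1},\tau_j)$,
\[
 \frac{\vartheta^2}{2j^2}+\frac{j^2}2=\vartheta+\frac{(j^2-\vartheta)^2}{2j^2}\leq\vartheta+2 .
\]
By Lemma \ref{lem:optimal}, $V(\ell)\leq\Gamma_\nu(\ell)+C+x$. This holds for all leaves with probability at least $1-e^{-x}$, which proves the lemma.
\end{proof}

\subsection{Lower bound}

We build the measure $\nu$ from a barrier given by Theorem \ref{thm:main}. We use the following estimate, which is proved in Appendix \ref{app:brownian}.

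\begin{lemma}
\label{lem:avoid}
There are universal constants $\epsilon_0\in(0,1)$ and $C$ with the following property. Let $X$ be a standard Brownian motion, $T\leq1$, and $\vartheta\geq0$ a non-decreasing step function on $[0,T]$. Let $\tau$ be a stopping time such that
\[
 \P(t\leq\tau\leq T)\leq\epsilon_0\exp\Big(-\frac12\int_0^t\vartheta^2\Big)\quad\text{for all }t\in[0,T].
\]
Then the event $\{\tau>T,\ X_T\geq\int_0^T\vartheta-C\}$ has positive probability.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:formula}]
Lemma \ref{lem:upper} gives $\E M\leq\gamma+C$. For the converse, we use the Gaussian concentration inequality $\P(M\geq\E M+x)\leq e^{-x^2/2}$. Together with Theorem \ref{thm:main}, it shows that $\calB(f_y)<\epsilon_0$ for $y=\E M+C$, if $C$ is large enough. Let $b$ be a barrier for $f_y$ such that $\E(N_b)<\epsilon_0$.

For each $v\in\T$, we put the mass $\epsilon_0^{-1}\P(v\text{ is a first crossing})$ on some leaf $\ell\geq v$. The total is less than $1$, and we spread the remainder over all leaves. This defines a probability measure $\nu$ such that
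\[
 \sum_{v\geq u}\P(v\text{ is a first crossing})\leq\epsilon_0\,\nu(u)\quad\text{for all }u\in\T .
\]
Fix a leaf $\ell$. Let $\tau$ be the first time $t_k$ such that $V(\ell_k)\geq b(\ell_k)$, or $+\infty$ if there is none. The last display implies that
\[
 \P(t\leq\tau\leq T)\leq\epsilon_0e^{-H(t)}\leq\epsilon_0e^{-\widehat H(t)}.
\]
On $\{\tau>T\}$ we have $X_T<b(\ell)\leq y$. Lemmas \ref{lem:avoid} and \ref{lem:optimal} therefore give $\Gamma_\nu(\ell)\leq y+C$. As $\ell$ is arbitrary, $\gamma\leq\E M+C$.
\end{proof}

\section{The time-inhomogeneous branching random walk}
\label{sec:time}

Assume that $\T$ has height $n$, that individuals of the same generation have the same number of children, and that $\xi_u$ is centred with a variance $\sigma_k^2$ that depends only on $k=|u|$. Let $Z_k$ be the size of generation $k$, and $(S_k)$ the random walk followed by one line of descent. No regularity in $k$ is assumed.

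The function $\phi_u$ then depends only on $|u|$, and \eqref{eqn:bellman} is the dynamic programming equation of an optimal stopping problem for $S$. Theorem \ref{thm:main} states that, up to a universal factor, for all $n$ and $y$,
\begin{equation}
 \label{eqn:stopping}
 \P(M_n\geq y)\asymp\inf_{\tau\leq n}\E\Big[Z_\tau\big(\ind{\tau<n}+\ind{\tau=n,\,S_n\geq y}\big)\Big],
\end{equation}
where the infimum is over stopping times. Whenever the maximum is tight around its median, for instance under the conditions of Fang \cite{Fan}, the level at which the right-hand side equals $1/2$ is a correct centring. For Gaussian displacements and deterministic offspring numbers, the centrings found in \cite{FaZ,Mal,Oui,Kri} are thus evaluations of this one quantity.

For any $\nu$, following at each step the child of smallest mass leads to a leaf such that $\nu(\ell_k)\leq1/Z_k$ for all $k$. The uniform measure is therefore optimal in \eqref{eqn:defGamma}, and
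\[
 \gamma=\sup\Bigg\{\sum_{k=1}^nx_k\ :\ \forall k\leq n,\ \sum_{j=1}^k\frac{x_j^2}{2\sigma_j^2}\leq\log Z_k\Bigg\}.
\]
For a piecewise constant environment, this is the problem that defines the speed in \cite{Mal}. On a general tree, $\nu$ selects the part of the population that produces the maximum.

\begin{remark}
Theorem \ref{thm:main} does not hold for all displacement laws. On the binary tree of height $n$, let the displacements be uniform on $\{0,1\}$, and take the target $f_n$. The event $\calA_{f_n}$ is the survival of a critical Galton--Watson process up to time $n$, so its probability is equivalent to $4/n$. On the other hand, \eqref{eqn:bellman} gives $\calB(f_n)=1$. We do not know for which non-Gaussian laws the theorem remains true. For a random tree, our results hold conditionally on the tree, and we make no claim about barriers chosen independently of it.
\end{remark}

\appendix

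\section{Proof of Lemma \ref{lem:avoid}}
\label{app:brownian}

We construct a law under which $X$ nearly follows the speed $\vartheta$, and whose density is small enough for $\tau$ to be avoided.

\emph{A slower speed.} Let $S(t)=\int_0^t\vartheta^2$. We define
\[
 \alpha=\vartheta\,\big(1-(1+S)^{-3/5}\big),\qquad A(t)=\int_0^t\alpha^2 .
\]
Both $\vartheta$ and $\alpha$ are non-decreasing. As $T\leq1$, this implies $\vartheta^2\geq S$ and $\alpha^2\geq A$. Consequently
\begin{equation}
 \label{eqn:slower}
 \int_0^T(\vartheta-\alpha)\leq\int_0^{+\infty}\frac{dr}{(1+r)^{3/5}\sqrt r}\leq C,\qquad
 A\leq S-\frac52\Big((1+S)^{2/5}-1\Big).
\end{equation}

\emph{A change of measure.} Let $\widetilde\P$ be the law under which $W_t=X_t-\int_0^t\alpha$ is a Brownian motion, and let $Y_t=\int_0^t\alpha\,dW$. The density of $\widetilde\P$ with respect to $\P$ at time $t$ is $\exp(Y_t+A(t)/2)$.

Let $\rho_0=0$. For $k\geq1$, let $\rho_k$ be the first time at which $A=k^3$, or $T$ if there is none. For each $k\geq1$ with $\rho_k<T$, consider the event
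\[
 E_k=\{Y_{\rho_k}(Y_{\rho_{k+1}}-Y_{\rho_k})\leq0\}.
\]
Under $\widetilde\P$, it has probability $1/2$ conditionally on the past at time $\rho_k$. Let $\Q$ be $\widetilde\P$ conditioned on all these events. Its density with respect to $\P$ at time $t$ is at most
\begin{equation}
 \label{eqn:density}
 2^{A(t)^{1/3}}\exp\big(Y_t+A(t)/2\big).
\end{equation}

Let $O_k=\sup_{\rho_k\leq t\leq\rho_{k+1}}|Y_t-Y_{\rho_k}|$. By symmetry, each $O_k$ has the same law under $\Q$ as under $\widetilde\P$, and so does $W_{\rho_1}$. The increment of $Y$ over $[\rho_k,\rho_{k+1}]$ has variance at most $3(k+1)^2$ under $\widetilde\P$. There is thus a universal $K$ such that the event
\[
 E=\big\{|W_{\rho_1}|\leq K\text{ and }O_k\leq K(k+1)^{9/8}\text{ for all }k\geq0\big\}
\]
satisfies $\Q(E)\geq1/2$. Under $\Q$ we have $|Y_{\rho_{k+1}}|\leq\max(|Y_{\rho_k}|,O_k)$. Hence, on $E$,
\begin{equation}
 \label{eqn:tube}
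 |Y_t|\leq g(t):=C\,(1+A(t))^{3/8}\quad\text{for all }t\leq T .
\end{equation}

\emph{The terminal position.} We claim that $W_T\geq-C$ on $E$. This is clear if $\rho_1=T$. Otherwise, $1/\alpha$ is non-increasing and at most $1$ after time $\rho_1$. As $Y+g\geq0$, an integration by parts gives
\[
 \int_{\rho_1}^T\frac{d(Y+g)}\alpha\geq-(Y+g)(\rho_1)\geq-C .
\]
Using $\alpha\geq\sqrt A$, we deduce
\[
 W_T-W_{\rho_1}=\int_{\rho_1}^T\frac{dY}\alpha\geq-C-C\int_1^{+\infty}\frac{dr}{(1+r)^{5/8}\sqrt r}\geq-C .
\]
With \eqref{eqn:slower}, this shows that $X_T\geq\int_0^T\vartheta-C$ on $E$, $\Q$-almost surely.

\emph{The stopping time.} For an integer $j\geq0$, consider the event
\[
 \{\tau\leq T,\ j\leq S(\tau)<j+1,\ |Y_\tau|\leq g(\tau)\}.
\]
It is measurable at time $\tau$, and by assumption its probability under $\P$ is at most $\epsilon_0e^{-j/2}$. On this event, by \eqref{eqn:slower} and \eqref{eqn:density}, the density of $\Q$ at time $\tau$ is at most
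\[
 \exp\Big(\frac j2-\frac54(1+j)^{2/5}+C(1+j)^{3/8}\Big).
\]
Since $\frac38<\frac25$, we can sum over $j$. Using \eqref{eqn:tube}, we obtain $\Q(E,\tau\leq T)\leq C\epsilon_0$. For $\epsilon_0$ small enough, it follows that $\Q(E,\tau>T)>0$. As $\Q$ is absolutely continuous with respect to $\P$, the lemma is proved.\qed

\section{Notation}

\begin{itemize}
 \item \emph{The branching random walk}
 \begin{itemize}
  \item $\T$, $\T^\circ$: the tree, and the set of individuals that are not leaves;
  \item $\pi u$, $u_k$, $\Omega(u)$: parent, ancestors and children of $u$;
  \item $\xi_u$, $\sigma_u^2$, $V(u)$: displacement, its variance, and position of $u$;
  \item $M$: maximal position of a leaf.
 \end{itemize}
 \item \emph{Barriers}
 \begin{itemize}
  \item $f$, $\calA_f$: the target, and the event that it is reached;
  \item $N_b$, $\calB(f)$, $m^*$: number of first crossings, its smallest mean, and the first moment threshold;
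  \item $\phi_u$: solution of \eqref{eqn:bellman};
  \item $e^{-U_u}$: probability that the descendants of $u$ miss the target.
 \end{itemize}
 \item \emph{The killed Brownian motion}
 \begin{itemize}
  \item $\omega$, $p$, $q$: killing rate, density and tail function;
  \item $a=U'$, $\mu=qa$, $s=p/q$, $\theta=a'/a$, $F=\theta/(s+\theta)$;
  \item $\calM$, $\calE$, $\calR$, $\Lambda$, $\calD$: the integrals of Section \ref{sec:estimates}; $\calK$: the killed mass.
 \end{itemize}
 \item \emph{The optimization problem}
 \begin{itemize}
  \item $\Gamma_\nu(\ell)$, $\gamma$: defined in \eqref{eqn:defGamma};
  \item $H$, $\widehat H$, $\vartheta$: entropy along a branch, its convex minorant, and the optimal speed.
 \end{itemize}
\end{itemize}

\end{document}
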